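\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{{\mathbb R}}
\def\Exp{{\mathbb E}}
\def\bE{{\mathbf E}}
\def\bP{{\mathbf P}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\Par{{\mathcal P}}
\def\M{{\mathcal M}}
\def\Q{{\mathcal Q}}
\def\Ham{{\mathcal H}}
\def\En{{\mathcal E}}
\def\A{{\mathcal A}}

\begin{document}

\title{The limit of the restricted smallest singular value\\of Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be an $N\times n$ standard Gaussian matrix with $n<N\le Ln$, and let $T$ be an arbitrary
subset of the unit sphere of $\R^n$. We determine $\inf_{x\in T}\|Gx\|$ up to an error $o(\sqrt n)$,
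uniformly in $T$. The answer is a variational formula in which $T$ interacts only with linear functionals
of a Brownian motion. Its simplest test functions give Gordon's lower bound, and for the whole sphere
it reduces to the Bai--Yin limit. No convexity, symmetry or product structure of $T$ is assumed.
The same proof yields a Parisi formula for the maximum of a mixed $p$-spin Hamiltonian
over an arbitrary subset of the sphere.
\end{abstract}

\section{Introduction}

Given an $N\times n$ real matrix $A$ and a non-empty set $T\subset S^{n-1}$,
the {\it restricted smallest singular value} of $A$ is
$$s(A,T)=\inf\limits_{x\in T}\|Ax\|.$$
The choice $T=S^{n-1}$ gives the ordinary smallest singular value.
Smaller sets appear in dimension reduction, regression and discrepancy theory.
The subject of this paper is the exact first order behaviour of $s(A,T)$.

For the whole sphere and $N/n\to\alpha>1$, one has $n^{-1/2}s(A,S^{n-1})\to\sqrt\alpha-1$ almost surely.
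This was proved by Silverstein \cite{Si} for Gaussian entries, by Bai and Yin \cite{BY}
for standardized i.i.d.\ entries with four moments, and by Tikhomirov \cite{T} for entries with two moments;
see \cite{CT} for dependent coordinates. Oymak and Tropp \cite{OT} established
universality laws for restricted singular values. These results indicate that the Gaussian matrix
is the reference case. They leave open the question addressed here:
{\it what is the value of $s(G,T)$ for a standard Gaussian matrix $G$ and a given set $T$?}

The basic tool for this question is Gordon's inequality \cite{Go},
\begin{equation}\label{gordon}
\Exp\, s(G,T)\ge\sqrt{N-1}-w(T),\qquad w(T)=\Exp\sup\limits_{x\in T}\langle x,g\rangle,
\end{equation}
where $g$ is a standard Gaussian vector. Its analogue for minimization over a {\it convex} set is
asymptotically sharp \cite{TOH}, \cite{OT}. For subsets of the sphere this is not so.
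Stojnic \cite{St1} improved the bound at the leading order for the discrete cube.
He later proposed, and evaluated numerically, a hierarchy of refinements of the type considered below \cite{St2}.

Minimizing $\|Gx\|$ over the cube is a spin glass problem, and replica predictions for orthogonally
invariant quadratic forms go back to \cite{MPR}. The model result of that theory is the Parisi formula for
mixed $p$-spin Hamiltonians. One of its two inequalities is due to Guerra \cite{Gu}.
The other was proved for the cube by Talagrand \cite{Ta1} and Panchenko \cite{P1},
for the sphere in \cite{Ta2}, and for products of vector spins in \cite{P2};
see \cite{AC2} for ground states and \cite{M1}, \cite{CM} for non-convex interactions.
All proofs of the second inequality known to us use the coordinates of the configuration space
or the geometry of the full sphere. We are not aware of an exact formula for a general set.

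To state our result, let $(B_r)_{0\le r\le1}$ be a standard Brownian motion in $\R^n$.
A {\it strategy in $T$} is a measurable function $x$ of the path $B$ taking finitely many values, all in $T$. Its {\it profile} is
$$Q_x(r)=\Exp\bigl\|\Exp(x\mid B_s,\ s\le r)\bigr\|^2.$$
This is a continuous non-decreasing function with $Q_x(1)=1$. For $\alpha=N/n$ we put
\begin{equation}\label{defG}
\G(T)=\sup\limits_\sigma\inf\limits_x\Bigl\{\int_0^1\bigl(2\sqrt\alpha\,\sigma-\sigma^2\bigr)dr
-\frac2{\sqrt n}\Exp\Bigl\langle x,\int_0^1\sigma\,dB\Bigr\rangle
+\sqrt\alpha\int_0^1\bigl(r-Q_x(r)\bigr)d\sigma(r)\Bigr\}.
\end{equation}
Here $x$ runs over strategies in $T$, and $\sigma$ runs over continuous functions $[0,1]\to(0,\sqrt\alpha]$
such that $1/\sigma$ is concave and non-increasing. Finally, let
$$\G_K(T)=\sup\bigl\{\min\nolimits_i\G(T_i):\ T\mbox{ is the union of at most $K$ non-empty sets }T_i\bigr\}.$$
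We call $T$ {\it homogeneous} if it is an orbit of a compact group of orthogonal transformations.

\begin{theor}\label{main}
For any $L>1$ and $\varepsilon>0$ there are $K$ and $n_0$, depending only on $L$ and $\varepsilon$, with the following property.
Let $n\ge n_0$, $n<N\le Ln$, and let $G$ be an $N\times n$ matrix with i.i.d.\ standard Gaussian entries.
Then for every non-empty $T\subset S^{n-1}$,
$$\Bigl|\frac1n\Exp\, s(G,T)^2-\G_K(T)\Bigr|\le\varepsilon.$$
If $T$ is homogeneous, then $\G_K(T)$ can be replaced by $\G(T)$.
\end{theor}

Since $s(G,T)$ is a $1$-Lipschitz function of $G$, it is within $o(\sqrt n)$ of its mean almost surely.
Thus the theorem describes the random quantity itself.
Restricting \eqref{defG} to constant functions $\sigma$ gives $(\sqrt\alpha-w(T)/\sqrt n)^2$, which is Gordon's bound.
For the whole sphere, strategies close to $B_1/\|B_1\|$ show that nothing better is possible,
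and we recover the limit $\sqrt\alpha-1$. In general, \eqref{defG} is the correction that turns
\eqref{gordon} into an equality, once $T$ is cut into a number of pieces which does not depend on the dimension.

After normalization, homogeneous sets include all binary linear codes, the sign vectors with a given number of
non-zero coordinates, permutation matrices, and Stiefel and Grassmann manifolds.
For the cube the formula becomes one-dimensional.

\begin{cor}\label{cube}
Let $N>n$ and $N/n\to\alpha<\infty$. Then $n^{-2}\min_{x\in\{-1,1\}^n}\|Gx\|^2$ converges almost surely to
the right-hand side of \eqref{defG}, evaluated with this $\alpha$, with $n=1$ and with $T=\{-1,1\}$.
\end{cor}

The proof is not specific to singular values. Let $\xi(r)=\sum_{p\ge2}\xi_pr^p$ be a non-zero polynomial
with non-negative coefficients. Let $H_\xi$ be the centered Gaussian process on $S^{n-1}$
with covariance $n\xi(\langle x,y\rangle)$, and set
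\begin{equation}\label{defP}
\Par(T)=\inf\limits_\gamma\sup\limits_x\Bigl\{\frac1{\sqrt n}\Exp\Bigl\langle x,\int_0^1\sqrt{\xi''}\,dB\Bigr\rangle
+\frac12\int_0^1\xi''(r)\gamma(r)\bigl(Q_x(r)-r\bigr)dr\Bigr\},
\end{equation}
where $\gamma:[0,1]\to[0,\infty)$ is non-decreasing.
Let $\Par_K(T)$ be the infimum of $\max_i\Par(T_i)$ over the same decompositions as above.

\begin{theor}\label{pspin}
For any $\xi$ and $\varepsilon>0$ there are $K$ and $n_0$ such that for all $n\ge n_0$ and all non-empty $T\subset S^{n-1}$,
$$\Bigl|\frac1n\Exp\sup\limits_{x\in T}H_\xi(x)-\Par_K(T)\Bigr|\le\varepsilon.$$
If $T$ is homogeneous, then $\Par_K(T)$ can be replaced by $\Par(T)$.
\end{theor}

For the cube this is the known ground state formula of \cite{AC2}, written in a martingale form
which comes from \cite{AC1} and \cite{M2}. The new feature of Theorems~\ref{main} and~\ref{pspin} is that the set is arbitrary.

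We outline the argument. Following \cite{Gu} and \cite{M1}, we add to the energy a linear field which is
revealed in several stages. We then track the free energy while the matrix is switched off and the field is switched on.
As in the adaptive interpolation of Barbier and Macris \cite{BM}, the strength of the field is adjusted
to the current {\it overlaps}, that is, inner products of independent samples from the Gibbs measure.
The derivative along such a path is explicit if the overlaps concentrate.
The usual perturbation arguments give concentration for {\it most} values of the parameters.
This is not enough: the path is dictated by the system, and it may run along the exceptional values,
at which the free energy has a corner.

Our main observation is that the corners disappear when the set is cut into suitable pieces.
We reweight the points so that each of them is selected with the same probability.
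Given the selected point, the disorder has a log-concave distribution, and this bounds
the second differences of the weights. On a set of points with nearly equal weights,
the bound passes to the free energy. Concentration of the overlaps at {\it all} parameter values then follows
from two integrations by parts. This replaces the synchronization mechanism of \cite{P2} and \cite{M1},
and neither ultrametricity nor the Parisi formula is used.
The weights are Schr\"odinger potentials from entropic optimal transport, where log-concavity of conditional
laws has been used to bound Hessians \cite{CP}. These steps occupy Section~\ref{regular section}.

The assumption $N>n$ enters only through the log-concavity of the Wishart distribution.
Our proof does not cover $N\le n$.

\section{Preliminaries}

The Euclidean norm and the operator norm are both denoted by $\|\cdot\|$,
and ${\rm sd}(Z)$ is the standard deviation of a random variable $Z$.
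Constants $C$ depend only on $L$ or $\xi$. Constants $C_\beta$ may also depend on a parameter $\beta\ge1$.
The symbols $o(\cdot)$ and $O(\cdot)$ refer to $n\to\infty$ with all other parameters fixed.
They are uniform in $N$, in the sets involved, and in $\theta$ (defined below) ranging over a bounded set.

We treat two models at once.
\begin{itemize}
\item[(W)] $H_*(x)=-\frac12\|Gx\|^2$ and $\omega=G^TG$. In this model we write $\Par(T)=-\G(T)/2$ and $\Par_K(T)=-\G_K(T)/2$.
\item[(P)] $H_*(x)=H_\xi(x)=\sum_p\sqrt{n\xi_p}\,\langle g_p,x^{\otimes p}\rangle$,
where $\omega=(g_p)$ consists of independent standard Gaussian tensors.
\end{itemize}
In both models $H_*$ is linear in $\omega$, and $\omega$ has a log-concave density.
In (W) that density is proportional to $\det(\omega)^{(N-n-1)/2}e^{-{\rm tr}\,\omega/2}$ on the positive definite cone.
By the standard bounds for norms of Gaussian matrices and tensors, the supremum of $|H_*|$ and the Lipschitz constant
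of $H_*$ on the sphere have expectations at most $Cn$. We put
$$\M(T)=\frac1n\Exp\sup\limits_{x\in T}H_*(x).$$
Gaussian concentration, applied to $s(G,S_i)$ in (W) and to $\sup_{S_i}H_*$ in (P), gives
\begin{equation}\label{unionM}
\M(S_1\cup\dots\cup S_m)\le\max\limits_i\M(S_i)+o(1),\qquad m\le n^2.
\end{equation}

\begin{lemma}[\cite{Pr}, \cite{BL}]\label{logconcave}
Let a random vector $(\omega,z)$ have a density proportional to $\exp(-\|z\|^2/2-U(\omega,z))$,
where $U$ is convex with values in $\R\cup\{+\infty\}$. Then for every vector $u$,
$$\log\Exp e^{\langle u,z\rangle}\le\Exp\langle u,z\rangle+\|u\|^2/2.$$
\end{lemma}

Indeed, by Pr\'ekopa's theorem the density of $z$ is $e^{-\|z\|^2/2}$ times a log-concave function.
The Brascamp--Lieb inequality then bounds the variance of $\langle u,z\rangle$ by $\|u\|^2$
under every exponential tilt of this density.

Next, we recall the multi-stage free energy. Fix $k\ge1$, and let
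$$\tau=\frac1{k+1},\qquad \zeta_j=j\tau\quad(0\le j\le k+1).$$
Let $z_0,\dots,z_k$ be standard Gaussian vectors in $\R^n$, independent of each other and of $\omega$.
For $\theta=(t,a)\in[0,\infty)\times\R^{k+1}$ put
$$H_\theta(x)=tH_*(x)+\sqrt n\sum\limits_{j=0}^ka_j\langle x,z_j\rangle.$$
A {\it system} on a finite set $S_0\subset S^{n-1}$ is a pair $(\theta,\Phi)$,
where $\Phi:S_0\to\R\cup\{-\infty\}$ is not identically $-\infty$. Given a system, define
\begin{equation}\label{recursion}
F_{k+1}=H_\theta(x)+\Phi(x),\quad F_k=\log\sum\limits_{x\in S_0}e^{F_{k+1}},\quad
F_{j-1}=\frac1{\zeta_j}\log\Exp_{z_j}e^{\zeta_jF_j}\quad(1\le j\le k),
\end{equation}
and $\psi(\theta,\Phi)=\Exp F_0$. By H\"older's inequality, each $F_j$ with $j\le k$ is a convex function
of $(\omega,z_0,\dots,z_j,\Phi)$. If $\Phi=0$ on a subset $S$ and $\Phi=-\infty$ elsewhere,
we write $F_S(\theta)=\psi(\theta,\Phi)/n$.

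The {\it tilted law} $\bP$ of the system, with expectation $\bE$, is the following distribution of $(\omega,z_0,\dots,z_k,x)$.
The pair $(\omega,z_0)$ keeps its original law. Given the preceding variables, $z_j$ has density $e^{\zeta_j(F_j-F_{j-1})}$
with respect to the Gaussian measure, and $x$ is selected with probability $e^{F_{k+1}-F_k}$.
So the density of $\bP$ with respect to the original law and the counting measure is
\begin{equation}\label{density}
\exp\Bigl(\sum\limits_{j=1}^{k+1}\zeta_j(F_j-F_{j-1})\Bigr)=\exp\bigl(H_\theta(x)+\Phi(x)-V\bigr),\qquad V=\tau\sum\limits_{j=0}^kF_j.
\end{equation}
Let $\F_j$ be generated by $\omega,z_0,\dots,z_j$, and put
$$m_j=\bE(x\mid\F_j),\quad C_j={\rm Cov}(x\mid\F_j),\quad q_j=\bE\|m_j\|^2\qquad(0\le j\le k),$$
with $m_{k+1}=x$, $C_{k+1}=0$ and $q_{k+1}=1$. The vector $q=(q_0,\dots,q_k)$ belongs to
$$\Q=\{q:\ 0\le q_0\le\dots\le q_k\le1\}.$$
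For $q\in\Q$ we always set $q_{-1}=0$ and $q_{k+1}=1$.
A {\it replica of level $j$} is a conditionally independent copy $x'$ of $x$ given $\F_j$, obtained by resampling
$z_{j+1},\dots,z_k$ and $x$. At level $k+1$ we take $x'=x$. Note that $\bE\langle x,x'\rangle=q_j$.

Differentiating \eqref{recursion} shows that a first derivative of $F_j$ is the conditional expectation, given $\F_j$,
of the corresponding derivative of $F_{k+1}$. In particular, as a function of $\sqrt n\sum_{l\le j}a_lz_l$,
the quantity $F_j$ has gradient $m_j$ and Hessian
$$K_j=\sum\limits_{l=j+1}^{k+1}\zeta_l\,\bE\bigl((m_l-m_{l-1})(m_l-m_{l-1})^T\mid\F_j\bigr),\qquad\mbox{so that}\quad \tau C_j\preceq K_j\preceq C_j.$$
For $0\le l\le k$ define
$$Y_l=\frac{\langle x,z_l\rangle}{\sqrt n},\qquad Z_l=\tau\sum\limits_{j=l}^k\langle x,m_j\rangle,\qquad
c_l(q)=1-\tau\sum\limits_{j=l}^kq_j\in[\zeta_l,1].$$
Fix $x$, and differentiate the logarithm of the joint density (with respect to the Lebesgue measure in $z_l$)
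in the variable $z_l$, in the direction $x$. The result is $\sqrt n\,(a_l(1-Z_l)-Y_l)$.
By integration by parts, it has mean zero, and its second moment is the mean of minus the second derivative. Hence
\begin{equation}\label{score}
\bE Y_l=a_lc_l(q),\qquad
\bE\bigl(Y_l-a_l(1-Z_l)\bigr)^2=\frac1n+a_l^2\,\tau\sum\limits_{j=l}^k\bE\langle x,K_jx\rangle.
\end{equation}
Consequently,
\begin{equation}\label{derivatives}
\partial_{a_l}F_S=a_lc_l(q),\qquad \partial_tF_S=\frac1n\bE H_*(x),\qquad|\partial_tF_S|\le C.
\end{equation}

\section{Regular sets and concentration of overlaps}\label{regular section}

Fix $\beta,R\ge1$ and $\delta>0$. For $\theta=(t,a)$ and $0\le l\le k$, write $\theta^\pm=(t,a\pm\delta e_l)$,
where $e_l$ is the $l$-th coordinate vector. We say that a finite set $S$ is {\it $\delta$-regular} if
$$F_S(\theta^+)+F_S(\theta^-)-2F_S(\theta)\le2\delta^2\quad\mbox{for all $l$ and all }\theta\in[0,\beta]\times[0,R]^{k+1}.$$
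In this section we show that every set of at most exponential size has a regular subset of proportional size,
and that on a regular set the overlaps concentrate.

\begin{lemma}\label{comparison}
Let $(\theta,\Phi)$ and $(\theta',\Phi')$ be two systems on $S_0$, and mark the quantities of the second one by primes.
With probability $1-O(n^{-1/2})$ under the tilted law of the first system,
$$F_j'-\psi'\le F_j-\psi+n^{3/4}\quad\mbox{for all }0\le j\le k+1.$$
\end{lemma}
\begin{proof}
For $1\le j\le k+1$ let $D_j=(F'_j-F'_{j-1})-(F_j-F_{j-1})$.
The variable $e^{\zeta_jD_j}$ is a ratio of two conditional probability densities,
with that of the first system in the denominator. So $\bE e^{\zeta_jD_j}\le1$, and $\bP\{D_j>s\}\le e^{-\tau s}$ for $s>0$.

The law of $(\omega,z_0)$ is not affected by tilting. The gradients of $F_0$ and $F_0'$ with respect to the underlying
Gaussian variables have norms $O(\sqrt n+\|G\|)$ in (W) and $O(\sqrt n)$ in (P).
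By the Gaussian Poincar\'e inequality, $F_0-\psi$ and $F_0'-\psi'$ are centered variables of variance $O(n)$.
It remains to apply Chebyshev's inequality and to add the increments $D_j$.
\end{proof}

The next lemma is the only place where log-concavity is used.

\begin{lemma}\label{potential}
Fix $\Lambda>0$, and let $|S_0|\le e^{\Lambda n}$. For every $\theta$ there is $\Phi_\theta:S_0\to\R$ such that
$\psi(\theta,\Phi_\theta)=0$ and $x$ is uniformly distributed on $S_0$ under the tilted law of $(\theta,\Phi_\theta)$.
The maximum of $\Phi_\theta$ is at most $O(n)$, and its average is at least $-O(n)$. Moreover, for each $\theta$ and $l$,
\begin{equation}\label{second difference}
2\Phi_\theta(x)-\Phi_{\theta^+}(x)-\Phi_{\theta^-}(x)\le\delta^2n+3n^{3/4}
\end{equation}
for all $x\in S_0$ outside a subset of relative size $O(n^{-1/2})$.
\end{lemma}
\begin{proof}
Let $\bar\Phi$ denote the average of $\Phi$ over $S_0$. Since $F_{j-1}\ge\Exp_{z_j}F_j$, we have
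$\psi(\theta,\Phi)\ge\max\Phi-Ctn$. Therefore the smooth convex function $\Phi\mapsto\psi(\theta,\Phi)-\bar\Phi$,
which does not change when a constant is added to $\Phi$, attains its minimum.
Let $\Phi_\theta$ be a minimizer, normalized by $\psi(\theta,\Phi_\theta)=0$.
The derivative of $\psi$ with respect to $\Phi(x)$ is the probability of selecting $x$, so this probability equals $1/|S_0|$.
Further, $\max\Phi_\theta\le Ctn$. By minimality and \eqref{derivatives}, $-\bar\Phi_\theta\le\psi(\theta,0)\le\log|S_0|+O(n)$.

Let $\theta'$ be one of $\theta^\pm$, and use primes for the system $(\theta',\Phi_{\theta'})$.
By Lemma~\ref{comparison} with the two systems interchanged, the event $\{V\le V'+n^{3/4}\}$ has $\bP'$-probability $1-O(n^{-1/2})$.
So for all $x$ outside a subset of relative size $O(n^{-1/2})$, its conditional probability given $x$ is at least $1/2$.
For such $x$, comparing the densities \eqref{density} and using that both laws of $x$ are uniform, we get
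$$\frac12\le\exp\bigl(n^{3/4}+\Phi_{\theta'}(x)-\Phi_\theta(x)\bigr)\,\bE\bigl(e^{H_{\theta'}(x)-H_\theta(x)}\mid x\bigr).$$
For fixed $x$, the function $H_\theta(x)$ is linear and $V$ is convex in $(\omega,z_0,\dots,z_k)$.
Hence Lemma~\ref{logconcave} applies to the conditional law $\bP(\cdot\mid x)$.
As $H_{\theta^\pm}(x)-H_\theta(x)=\pm\delta\sqrt n\langle x,z_l\rangle$, we obtain
$$\Phi_\theta(x)-\Phi_{\theta^\pm}(x)\le\pm\delta n\,\bE(Y_l\mid x)+\frac{\delta^2n}2+n^{3/4}+\log2.$$
Adding the two inequalities gives \eqref{second difference}.
\end{proof}

\begin{prop}\label{regular}
For any $\beta,R,k,\delta,\Lambda$ there is $c_{\ref{regular}}>0$ such that, for all large $n$,
every non-empty $S_0\subset S^{n-1}$ with $|S_0|\le e^{\Lambda n}$ contains a $\delta$-regular subset
of cardinality at least $c_{\ref{regular}}|S_0|$.
\end{prop}
\begin{proof}
Let $\eta>0$ be a small number independent of $n$. Take a finite $\eta$-net $\Theta_0$ in $[0,\beta]\times[0,R]^{k+1}$,
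and let $\Theta$ consist of the points $\theta\in\Theta_0$ together with all their shifts $\theta^\pm$.
By Lemma~\ref{potential} and Markov's inequality, at least half of the points $x\in S_0$ satisfy both
$|\Phi_\theta(x)|=O(n)$ for all $\theta\in\Theta$ and \eqref{second difference} for all $\theta\in\Theta_0$ and all $l$.
Sort these points according to the integer parts of the numbers $\Phi_\theta(x)/(\eta n)$, $\theta\in\Theta$.
There are $O(1)$ classes. So one class $S$ has at least $c_{\ref{regular}}|S_0|$ elements,
and each $\Phi_\theta$, $\theta\in\Theta$, varies by at most $\eta n$ on it.

Fix $\theta\in\Theta$. Since $\psi(\theta,\cdot)$ is monotone and commutes with adding constants,
$$nF_S(\theta)\le\psi(\theta,\Phi_\theta)-\min\limits_S\Phi_\theta=-\min\limits_S\Phi_\theta.$$
For the opposite bound, apply Lemma~\ref{comparison} with $j=k+1$ to $(\theta,\Phi_\theta)$ and to the system defining $F_S(\theta)$.
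The event $\{x\in S\}$ has probability at least $c_{\ref{regular}}$, so it meets the event of that lemma.
Hence some $x\in S$ satisfies $-nF_S(\theta)\le\Phi_\theta(x)+n^{3/4}$. Therefore
$$|nF_S(\theta)+\Phi_\theta(x)|\le\eta n+n^{3/4}\quad\mbox{for all }x\in S,\ \theta\in\Theta.$$
By \eqref{second difference}, the second differences of $F_S$ at the points of $\Theta_0$ are at most $\delta^2+4\eta+o(1)$.
By \eqref{derivatives}, the Lipschitz constant of $F_S$ on a bounded set does not depend on $n$ or $S$.
So $S$ is $\delta$-regular if $\eta$ is small enough.
\end{proof}

From now on, $\bP$ is the tilted law of the system defining $F_S(\theta)$.

\begin{lemma}\label{covariance}
If $a_j\ge\tau$ for all $j$, then $\bE\|C_j\|\le q_{j+1}-q_j+\tau^{-4}/n$ for $0\le j\le k$.
\end{lemma}
\begin{proof}
We have
$$C_j=\bE\bigl((m_{j+1}-m_j)(m_{j+1}-m_j)^T\mid\F_j\bigr)+\bE(C_{j+1}\mid\F_j).$$
The expected trace of the first term is $q_{j+1}-q_j$, and the second term vanishes for $j=k$.
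For $j<k$, the conditional density of $z_{j+1}$ given $\F_j$ is proportional to $e^{-U}$, where $U=\|z_{j+1}\|^2/2-\zeta_{j+1}F_{j+1}$.
Integration by parts gives
$$I-n\zeta_{j+1}a_{j+1}^2\,\bE(K_{j+1}\mid\F_j)=\bE(\nabla^2U\mid\F_j)=\bE(\nabla U\,\nabla U^T\mid\F_j)\succeq0.$$
Since $\tau C_{j+1}\preceq K_{j+1}$, the second term has norm at most $\tau^{-4}/n$.
\end{proof}

For a replica $x'$ of level $j$, put
$$\rho_j={\rm sd}\bigl(\langle x,x'\rangle\bigr),\qquad\bar\rho=\tau\sum\limits_{j=0}^k\rho_j.$$

\begin{prop}\label{overlaps}
Let $k+1=b^3$ with $b$ an integer, let $\delta=\tau^{3/2}/2$, and let $S$ be $\delta$-regular.
Then for all large $n$ and all $\theta\in[0,\beta]\times[\tau,R]^{k+1}$ we have $\bar\rho\le11\,b^{-1/2}$.
\end{prop}
\begin{proof}
Write $s_j^2=\bE\|C_j\|$ and $U_j=\|m_j\|^2$. By Lemma~\ref{covariance}, $\sum_js_j^2\le1+o(1)$,
and so $\tau\sum_js_j\le\sqrt\tau+o(1)$. For a replica $x'$ of level $j$, conditioning on $\F_j$ shows that each of
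$$\bE\langle x-m_j,m_j\rangle^2,\qquad\bE\langle x-m_j,x'\rangle^2,\qquad\bE\langle x,K_jx\rangle$$
is at most $s_j^2$. In particular,
\begin{equation}\label{rho}
\rho_j\le2s_j+{\rm sd}(U_j).
\end{equation}

Apply Lemma~\ref{comparison}, with $j=k+1$, to the systems defining $F_S(\theta)$ and $F_S(\theta^\pm)$. With probability $1-o(1)$,
$$\frac{F_S(\theta)-F_S(\theta^-)}\delta-o(1)\le Y_l\le\frac{F_S(\theta^+)-F_S(\theta)}\delta+o(1).$$
By regularity, $Y_l$ is within $\delta+o(1)$ of a non-random number on this event.
By \eqref{score}, the $L_2$-distance between $Z_l$ and $1-Y_l/a_l$ is at most $\sqrt\tau+o(1)$.
Since $|Z_l|\le1$ and $\delta/a_l\le\sqrt\tau/2$, it follows that ${\rm sd}(Z_l)\le\frac32\sqrt\tau+o(1)$.
Replacing each $\langle x,m_j\rangle$ in $Z_l$ by $U_j$ costs at most $\tau\sum_js_j$ in $L_2$. Thus, for large $n$,
$${\rm sd}\Bigl(\tau\sum\limits_{j=l}^kU_j\Bigr)\le3\sqrt\tau,\qquad0\le l\le k.$$

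Divide $\{0,\dots,k\}$ into $b$ blocks of $b^2$ consecutive indices.
The average of $U_j$ over a block is $b$ times a difference of two such sums,
so its standard deviation is at most $6b\sqrt\tau=6b^{-1/2}$.
For $i<j$ we have
$$\bE(U_j-U_i)^2\le4\bE\|m_j-m_i\|^2=4(q_j-q_i).$$
Hence, if $q$ increases by $u$ within the block containing $j$, then ${\rm sd}(U_j)\le6b^{-1/2}+2\sqrt u$.
The $b$ increments $u$ add up to at most one, so $\tau\sum_j{\rm sd}(U_j)\le8b^{-1/2}$.
Together with \eqref{rho}, this proves the statement.
\end{proof}

\section{Interpolation on a regular set}

For $q\in\Q$ and $r\in[0,1]$, put
$$\zeta_q(r)=\tau\,|\{j\le k:\,q_j\le r\}|,\qquad
\chi_q(r)=\int_r^1\zeta_q=\tau\sum\limits_{j=0}^k\bigl(1-\max(r,q_j)\bigr).$$
Thus $\zeta_q=\zeta_j$ on $(q_{j-1},q_j)$. Define
$$\Ham_t(q)=\frac12\int_0^1\varphi_t\bigl(r,\chi_q(r)\bigr)dr,\qquad
\varphi_t(r,\chi)=\begin{cases}-\alpha(1+t\chi)^{-2}&\mbox{in (W),}\\2t\xi''(r)\chi&\mbox{in (P).}\end{cases}$$
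In both models $\varphi_t$ is non-decreasing and concave in $\chi\ge0$, while $\chi_q(r)$ is concave in $q$.
Therefore $\Ham_t$ is concave on $\Q$.

\begin{lemma}\label{energy}
For every finite $S$ and every $\theta$ with $t\le\beta$, we have $|\partial_tF_S-\Ham_t(q)|\le C_\beta\,\bar\rho$.
\end{lemma}
\begin{proof}
In (P), Gaussian integration by parts in \eqref{density} gives
$$\frac1n\bE H_*(x)=t\Bigl(\xi(1)-\tau\sum\limits_{j=0}^k\bE\xi(\langle x,x^j\rangle)\Bigr),$$
where $x^j$ is a replica of level $j$. Since $\Ham_t(q)=t(\xi(1)-\tau\sum_j\xi(q_j))$, the claim follows.

Consider (W). For $0\le j\le k+1$ let $y_j=N^{-1}\bE\langle Gx,Gx'\rangle$, where $x'$ is a replica of level $j$.
Then $\partial_tF_S=-\alpha y_{k+1}/2$. Fix $j$, and mark by primes the quantities computed from the resampled variables.
The logarithm of the joint density of the original and the resampled variables is
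$$U=\sum\limits_{l=1}^{k+1}\zeta_l(F_l-F_{l-1})+\sum\limits_{l=j+1}^{k+1}\zeta_l(F'_l-F'_{l-1}),\qquad F'_j=F_j.$$
Also, $\nabla_GF_l=-tGM_l$, where $M_l=\bE(xx^T\mid\F_l)$ and $M_{k+1}=xx^T$. Integration by parts in $G$ yields
\begin{equation}\label{ibp}
Ny_j=Nq_j+\bE\langle Gx,(\nabla_GU)x'\rangle.
\end{equation}
We have $\bE\langle Gx,GM_lx'\rangle=\bE\langle Gx,Gx''\rangle\langle x'',x'\rangle$, where $x''$ is a new replica of $x$ of level $l$.
The pair $(x'',x')$ has level $\min(l,j)$, and $\Exp\|G\|^4\le CN^2$. So, by the Cauchy--Schwarz inequality,
$$\bigl|N^{-1}\bE\langle Gx,GM_lx'\rangle-y_lq_{\min(l,j)}\bigr|\le C\rho_{\min(l,j)}.$$
In the same way,
$$\bigl|N^{-1}\bE\langle Gx,GM'_lx'\rangle-y_jq_l\bigr|\le C\rho_l,\qquad l\ge j.$$
Here $\rho_{k+1}=0$. In the two sums defining $U$, each $F_l$ and $F'_l$ has coefficient $-\tau$,
apart from $F_{k+1}$, $F'_{k+1}$ and $F'_j$, whose coefficients are at most one in absolute value.
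Hence \eqref{ibp} becomes
\begin{equation}\label{SD}
y+t\,y\circ q=q+E,\qquad|E_j|\le C_\beta(\rho_j+\bar\rho),
\end{equation}
where for $u,v\in\R^{k+2}$ we write
$$\hat u_j=\sum\limits_{l=j+1}^{k+1}\zeta_l(u_l-u_{l-1}),\qquad
(u\circ v)_j=\sum\limits_{l=1}^j\zeta_l(u_lv_l-u_{l-1}v_{l-1})+u_j\hat v_j+v_j\hat u_j.$$

This is the multiplication of Parisi matrices \cite{MP}; we verify the properties we need.
Direct computation gives
$$\zeta_j\bigl((u\circ v)_j-(u\circ v)_{j-1}\bigr)=\hat u_{j-1}\hat v_{j-1}-\hat u_j\hat v_j.$$
So $(\widehat{u\circ v})_j=\hat u_j\hat v_j$, and clearly $(u\circ v)_0=u_0\hat v_0+v_0\hat u_0$.
A vector $u$ is determined by $u_0,\hat u_0,\dots,\hat u_k$.
Therefore $\circ$ is commutative and associative, with unit $(0,\dots,0,1)$.
For a smooth function $f$ on $[0,1]$, define a vector $f[q]$ by
$$f[q]_j=\int_0^{q_j}f'(\chi_q(r))\,dr\quad(j\le k),\qquad f[q]_{k+1}=f(0)+\int_0^1f'(\chi_q(r))\,dr.$$
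Then $\widehat{f[q]}_j=f(\hat q_j)$ for $j\le k$, and $f[q]_0=q_0f'(\hat q_0)$.
Hence $f\mapsto f[q]$ is an algebra homomorphism which sends the identity function to $q$.

Solving \eqref{SD}, we get $y=f_1[q]+E\circ f_2[q]$ with $f_1(\chi)=\chi/(1+t\chi)$ and $f_2(\chi)=1/(1+t\chi)$.
The entries of $f_2[q]$ are bounded by $1+t$, and $(u\circ v)_{k+1}=u_{k+1}v_{k+1}-\tau\sum_{l\le k}u_lv_l$. So
$$\Bigl|y_{k+1}-\int_0^1\frac{dr}{(1+t\chi_q(r))^2}\Bigr|\le(1+t)\Bigl(|E_{k+1}|+\tau\sum\limits_{l=0}^k|E_l|\Bigr)\le C_\beta\,\bar\rho,$$
as required.
\end{proof}

It is now convenient to use the variances $\Delta_j=a_j^2$ as variables. We write $f(t,\Delta)=F_S(t,a)$.
By \eqref{derivatives}, for $\Delta_j>0$,
\begin{equation}\label{variance derivative}
\partial_{\Delta_j}f=\tfrac12c_j(q)\in\bigl[\tfrac12\zeta_j,\tfrac12\bigr].
\end{equation}
For $q\in\Q$ define
$$\ell(\Delta,q)=\frac12\sum\limits_{j=0}^k\Delta_jc_j(q),\qquad
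v_j(t,q)=\int_{q_{j-1}}^{q_j}\partial_\chi\varphi_t\bigl(r,\chi_q(r)\bigr)dr\ge0,$$
$$\En(q)=\int_0^\beta\Ham_t(q)\,dt,\qquad\Delta(q)=\int_0^\beta v(t,q)\,dt.$$
Observe that
\begin{equation}\label{gradients}
\partial_{q_j}\Ham_t(q)=-\frac\tau2\sum\limits_{l\le j}v_l(t,q),\qquad\partial_{q_j}\ell(\Delta,q)=-\frac\tau2\sum\limits_{l\le j}\Delta_l.
\end{equation}
By concavity, it follows that
\begin{equation}\label{tangent}
\Ham_t(q')-\ell(v(t,q),q')\le\Ham_t(q)-\ell(v(t,q),q)\quad\mbox{for all }q,q'\in\Q.
\end{equation}
We fix $R=R(\beta)$ so that $R^2\ge1+\beta\sup\partial_\chi\varphi_t$, where the supremum is over
$t\le\beta$, $r,\chi\in[0,1]$ and $\alpha\le L$.

\begin{prop}\label{interpolation}
Let $k$, $\delta$ and $S$ be as in Proposition~\ref{overlaps}, and put
$$\A_S(q)=f(0,\Delta(q))+\En(q)-\ell(\Delta(q),q).$$
Then for all large $n$,
$$\bigl|f(\beta,0)-\min\limits_{q\in\Q}\A_S(q)\bigr|\le C_\beta\,b^{-1/2}.$$
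\end{prop}
\begin{proof}
Let $\Delta^0=(\tau^2,\dots,\tau^2)$. By \eqref{variance derivative}, adding $\Delta^0$ to the second argument
changes $f$ by at most $\tau/2$. Denote by $q(t,\Delta)$ the vector $q$ of the system with parameters $(t,\Delta)$;
it is a continuous function. For a continuous curve $\tilde q:[0,\beta]\to\Q$, consider the path
$$\Delta^t=\Delta^0+\int_t^\beta v(s,\tilde q(s))\,ds,\qquad0<t\le\beta,$$
and let $\Delta^*=\int_0^\beta v(s,\tilde q(s))\,ds$. Along this path all amplitudes $a_j$ stay in $[\tau,R]$.
Write $q(t)=q(t,\Delta^t)$. Proposition~\ref{overlaps}, Lemma~\ref{energy} and \eqref{variance derivative} give
\begin{equation}\label{path}
\Bigl|f(\beta,0)-f(0,\Delta^*)-\int_0^\beta\bigl(\Ham_t(q(t))-\ell(v(t,\tilde q(t)),q(t))\bigr)dt\Bigr|\le C_\beta\,b^{-1/2}.
\end{equation}

First take $\tilde q(t)$ equal to a constant $q\in\Q$. Then $\Delta^*=\Delta(q)$.
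By \eqref{tangent}, the integral in \eqref{path} is at most $\En(q)-\ell(\Delta(q),q)$.
Hence $f(\beta,0)\le\A_S(q)+C_\beta b^{-1/2}$.

For the opposite bound, we choose the curve so that $\tilde q(t)=q(t)$. This is possible by Peano's theorem, applied backwards in time
to the equation
$$\frac d{dt}\Delta^t=-v\bigl(t,q(t,\Delta^t)\bigr),\qquad\Delta^\beta=\Delta^0,$$
whose right-hand side is bounded and continuous. Now \eqref{tangent} and \eqref{path} show that for {\it every} $q\in\Q$,
\begin{equation}\label{lower}
f(\beta,0)\ge f(0,\Delta^*)+\En(q)-\ell(\Delta^*,q)-C_\beta\,b^{-1/2}.
\end{equation}
Let $q$ maximize $\En(q)-\ell(\Delta^*,q)$ over $\Q$. By \eqref{gradients}, the $j$-th partial derivative of this function is $\tau u_j/2$, where
$$u_j=\sum\limits_{l\le j}\bigl(\Delta^*_l-\Delta_l(q)\bigr).$$
Consider a maximal block of indices $j\le k$ on which $q_j$ is constant.
The sums $\sum_{l\le j}\Delta_l(q)$ are constant on the block, so $u_j$ is non-decreasing there.
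If the common value of $q_j$ is positive, the first coordinate of the block can be decreased, whence $u_j\ge0$ on the block.
If the common value is zero, then $u_j=\sum_{l\le j}\Delta_l^*\ge0$ as well.
If the common value is less than one, the last coordinate can be increased, whence $u_j\le0$ on the block.

Thus $u_j=0$ when $q_j<1$, and $u_j$ is non-negative and non-decreasing on the block where $q_j=1$.
In other words, $\Delta^*-\Delta(q)$ has non-negative coordinates and is supported on the indices with $q_j=1$.
For those indices $c_j(q)=\zeta_j$. So \eqref{variance derivative} implies
$$f(0,\Delta^*)-f(0,\Delta(q))\ge\ell(\Delta^*-\Delta(q),q).$$
Substituting this into \eqref{lower}, we get $f(\beta,0)\ge\A_S(q)-C_\beta b^{-1/2}$.
\end{proof}

\section{Discretization and proof of Theorem~\ref{main}}

We first relate $\A_S$ to the functionals \eqref{defG} and \eqref{defP}.
For $q\in\Q$ let $\gamma_q=\beta\zeta_q$, and put
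\begin{align*}
&\sigma_q=\frac{\sqrt\alpha}{1+\beta\chi_q},&&\kappa(q)=\int_0^1\Bigl(\frac{\sigma_q^2}2-\sqrt\alpha\,\sigma_q\Bigr)dr&&\mbox{in (W)},\\
&\sigma_q=\sqrt{\xi''},&&\kappa(q)=0&&\mbox{in (P)}.
\end{align*}
For any non-empty $S\subset S^{n-1}$ define
\begin{equation}\label{defPq}
\Par(S,q)=\kappa(q)+\sup\limits_x\Bigl\{\frac1{\sqrt n}\Exp\Bigl\langle x,\int_0^1\sigma_q\,dB\Bigr\rangle
+\frac12\int_0^1\sigma_q^2\gamma_q\bigl(Q_x(r)-r\bigr)dr\Bigr\},
\end{equation}
where $x$ runs over strategies in $S$. In (W), the function $\sigma_q$ is admissible in \eqref{defG},
and $\sigma_q^2\gamma_q\,dr=\sqrt\alpha\,d\sigma_q$. So $-2\Par(S,q)$ is the inner infimum in \eqref{defG} for $\sigma=\sigma_q$.
In both models, therefore, $\Par(S)\le\Par(S,q)$.

The quantity $\Par(S,q)$ is monotone in $S$ and invariant under orthogonal transformations of $S$.
It is $C_\beta$-Lipschitz in $q$ with respect to the maximum norm.
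Replacing the values of a strategy by nearby points, we also see that
\begin{equation}\label{enlarge}
\Par(S',q)\le\Par(S,q)+C\beta\eta\quad\mbox{if every point of $S'$ is within $\eta$ of a point of $S$.}
\end{equation}

\begin{lemma}\label{control}
For a finite set $S$ we have $|\A_S(q)-\beta\Par(S,q)|\le n^{-1}\log|S|$.
For finite sets $S_1,\dots,S_m$ with $m\le n^2$ we have, uniformly in $q$,
\begin{equation}\label{unionP}
\Par(S_1\cup\dots\cup S_m,q)\le\max\limits_i\Par(S_i,q)+o(1).
\end{equation}
\end{lemma}
\begin{proof}
We drop the subscript $q$. In both models $\Delta_j(q)=\beta^2\int_{q_{j-1}}^{q_j}\sigma^2$.
Use the same formula to define $\Delta_{k+1}$, and introduce one more Gaussian vector $z_{k+1}$.
Let $J(S)$ be the value obtained from
$$\max\limits_{x\in S}\sum\limits_{j=0}^{k+1}\sqrt{n\Delta_j}\,\langle x,z_j\rangle$$
by applying $\zeta_j^{-1}\log\Exp_{z_j}e^{\zeta_j(\cdot)}$ for $j=k+1,\dots,1$, and then $\Exp_{z_0}$.
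Replacing the maximum by the logarithm of the sum of exponentials increases the value by at most $\log|S|$.
After this replacement the step $j=k+1$ simply adds $n\Delta_{k+1}/2$. Hence
\begin{equation}\label{J}
0\le f(0,\Delta(q))+\frac{\Delta_{k+1}}2-\frac{J(S)}n\le\frac{\log|S|}n.
\end{equation}

We represent $J(S)$ as in \cite{AC1}. By the Hopf--Cole transformation on each interval $(q_{j-1},q_j)$,
we have $J(S)=u(0,0)$, where
$$\partial_ru+\frac{n\beta^2\sigma^2}2\bigl({\rm tr}\,\nabla^2u+\zeta\|\nabla u\|^2\bigr)=0,\qquad u(1,h)=\max\limits_{x\in S}\langle x,h\rangle.$$
For a bounded adapted process $v$, let $h_0=0$ and $dh=\sqrt n\beta\sigma\,dB+n\beta^2\sigma^2\zeta v\,dr$. It\^o's formula gives
$$\Exp u(1,h_1)-\frac{n\beta^2}2\Exp\int_0^1\sigma^2\zeta\|v\|^2dr
=J(S)-\frac{n\beta^2}2\Exp\int_0^1\sigma^2\zeta\|v-\nabla u(r,h_r)\|^2dr.$$
So $J(S)$ is the supremum of the left-hand side over $v$.
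Write $\Exp u(1,h_1)$ as the supremum of $\Exp\langle x,h_1\rangle$ over strategies $x$.
For a fixed $x$, the best choice is $v_r=\Exp(x\mid B_s,\ s\le r)$. Thus
$$\frac{J(S)}{n\beta}=\sup\limits_x\Bigl\{\frac1{\sqrt n}\Exp\Bigl\langle x,\int_0^1\sigma\,dB\Bigr\rangle+\frac12\int_0^1\sigma^2\gamma\,Q_x\,dr\Bigr\}.$$
Next, $\chi(r)+r\zeta(r)$ equals $c_j(q)$ on $(q_{j-1},q_j)$ for $j\le k$, and it equals $1$ on $(q_k,1)$. So
$$\ell(\Delta(q),q)+\frac{\Delta_{k+1}}2=\frac{\beta^2}2\int_0^1\sigma^2(\chi+r\zeta)\,dr.$$
Finally, $\En(q)$ equals $-\frac{\alpha\beta}2\int_0^1(1+\beta\chi)^{-1}dr$ in (W), and $\frac{\beta^2}2\int_0^1\xi''\chi\,dr$ in (P).
In both cases $\En(q)-\frac{\beta^2}2\int_0^1\sigma^2\chi\,dr=\beta\kappa(q)$.
Together with \eqref{J}, these identities prove the first assertion.

They also show that $\Par(S,q)-J(S)/(n\beta)$ does not depend on $S$. So it suffices to prove \eqref{unionP} for $J/n$.
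Since $e^{\zeta\max_iX_i}\le\sum_ie^{\zeta X_i}$, moving a maximum of $m$ terms through one step of the recursion costs at most $\tau^{-1}\log m$.
In the last step we have a maximum of $m$ functions of $z_0$ which are $C_\beta\sqrt n$-Lipschitz.
By Gaussian concentration, this step costs at most $C_\beta\sqrt{n\log m}$.
\end{proof}

The next lemma shows that nothing is lost by restricting the test functions to those coming from $\Q$.
Let $C_0$ be a constant such that $\M(S^{n-1})\le C_0$.

\begin{lemma}\label{test functions}
Let $\varepsilon>0$. If $\beta$ is large enough, and $k$ is large enough depending on $\beta$, then for every $n$
and every $S\subset S^{n-1}$ with $\Par(S)\le C_0$,
$$\min\limits_{q\in\Q}\Par(S,q)\le\Par(S)+\varepsilon.$$
\end{lemma}
\begin{proof}
Any non-decreasing function with values in $[0,\beta]$, rounded down to a multiple of $\beta\tau$,
coincides almost everywhere with $\gamma_q$ for some $q\in\Q$.

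In (W), integration by parts turns the expression in braces in \eqref{defG} into
\begin{equation}\label{by parts}
\int_0^1(\sqrt\alpha\,\sigma-\sigma^2)\,dr-\frac2{\sqrt n}\Exp\Bigl\langle x,\int_0^1\sigma\,dB\Bigr\rangle
+\sqrt\alpha\Bigl(\sigma(0)Q_x(0)+\int_0^1\sigma\,dQ_x\Bigr).
\end{equation}
Given an admissible $\sigma$, let $D(r)=\min\bigl(\sqrt\alpha/\sigma(r),\,1+\beta(1-r)\bigr)$.
This function is concave and non-increasing, $D(1)=1$, and $-D'$ takes values in $[0,\beta]$.
Let $\gamma_q$ be the rounding of $-D'$. Then $\sigma_q\ge\sigma$, and
$$\|\sigma_q-\sigma\|_{L_2[0,1]}\le\sqrt\alpha\,(\beta^{-1/2}+\beta\tau).$$
When $\sigma$ is replaced by $\sigma_q$, the last term of \eqref{by parts} does not decrease,
and the other terms change by at most $C(\beta^{-1/2}+\beta\tau)$. This proves the claim in (W).

In (P), take any $\gamma$ for which the supremum in \eqref{defP} is at most $C_0+1$.
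Let $r_0=\inf\{r:\gamma(r)>\beta\}$, with $r_0=1$ if there is no such $r$. A constant strategy shows that
$$\frac\beta2\int_{r_0}^1\xi''(r)(1-r)\,dr\le C_0+1,$$
so $r_0$ is close to one when $\beta$ is large. Suppose that $r_0<1$. Given a strategy $x$ and a small $s>0$,
construct a strategy $\tilde x$ which has the same conditional law as $x$ given the path up to time $r_0$,
using only the increment $B_{r_0+s}-B_{r_0}$ as additional randomness.
Then $Q_{\tilde x}=Q_x$ on $[0,r_0]$, and $Q_{\tilde x}=1$ on $[r_0+s,1]$.
The first terms in \eqref{defP} for $x$ and $\tilde x$ differ by at most $C\sqrt{1-r_0}$.
Also, $\gamma(r)(1-r)\ge\beta(Q_x(r)-r)$ for $r>r_0$.
Letting $s\to0$, we conclude that replacing $\gamma$ by $\min(\gamma,\beta)$ increases the supremum by at most $C\sqrt{1-r_0}$.
Rounding increases it by at most $C\beta\tau$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{pspin}]
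It suffices to compare $\M(T)$ with $\Par_K(T)$, and with $\Par(T)$ in the homogeneous case, up to a constant multiple of $\varepsilon$.
We choose $\beta$ large depending on $\varepsilon$, then $k+1=b^3$ large depending on $\beta$, and finally $n$ large.
Put $\delta=\tau^{3/2}/2$ and $\eta=\beta^{-2}$.

Let $T'$ be a maximal $\eta$-separated subset of $T$, so that $|T'|\le(3\beta^2)^n$.
Applying Proposition~\ref{regular} repeatedly to the points which remain, we partition $T'$ into $\delta$-regular sets
$S_1,\dots,S_m$ with $m=O(n)$. For every finite $S$,
$$0\le F_S(\beta,0)-\beta\M(S)\le n^{-1}\log|S|.$$
Hence Proposition~\ref{interpolation} and Lemma~\ref{control} give, for each $i$,
\begin{equation}\label{pieces}
\bigl|\M(S_i)-\min\limits_{q\in\Q}\Par(S_i,q)\bigr|\le\frac{2\log(3\beta^2)}\beta+C_\beta\,b^{-1/2}\le\varepsilon.
\end{equation}

{\it Upper bound.} By the Lipschitz estimate for $H_*$, \eqref{unionM} and \eqref{pieces},
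$$\M(T)\le\M(T')+\varepsilon\le\max\limits_i\M(S_i)+2\varepsilon\le\min\limits_{q\in\Q}\Par(T,q)+3\varepsilon.$$
If $\Par(T)\le C_0$, then Lemma~\ref{test functions} yields $\M(T)\le\Par(T)+4\varepsilon$. Otherwise this inequality is trivial.
It holds for every set. So we may apply it to the parts of any decomposition of $T$ and use \eqref{unionM} again.
This gives $\M(T)\le\Par_K(T)+5\varepsilon$ for every fixed $K$ and all large $n$.

{\it Lower bound.} Since $\Par(S,\cdot)$ is $C_\beta$-Lipschitz, there is a finite set $\Q_0\subset\Q$, independent of $n$ and $S$,
on which its minimum is attained up to $\varepsilon$. Let $K=|\Q_0|$.
By \eqref{pieces}, we can assign to each $S_i$ a point $q\in\Q_0$ with $\Par(S_i,q)\le\M(T)+2\varepsilon$.
Let $T_q$ be the set of points of $T$ within $\eta$ of some $S_i$ assigned to $q$. The sets $T_q$ cover $T$.
By \eqref{unionP} and \eqref{enlarge}, the non-empty ones satisfy
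\begin{equation}\label{final}
\Par(T_q)\le\Par(T_q,q)\le\M(T)+4\varepsilon.
\end{equation}
Hence $\Par_K(T)\le\M(T)+4\varepsilon$.

{\it Homogeneous sets.} Let $T$ be an orbit of a compact group. The sets $T_q$ are closed,
and one of them has invariant measure at least $1/K$.
A Haar distributed translate of this set contains any given point of $T$ with probability at least $1/K$.
So some $\lceil K\log(|T'|+1)\rceil=O(n)$ translates cover $T'$.
Intersect them with $T'$, and use the orthogonal invariance of $\Par(\cdot,q)$ together with \eqref{final}, \eqref{unionP} and \eqref{enlarge}.
We obtain $\Par(T)\le\Par(T,q)\le\M(T)+6\varepsilon$. The opposite inequality was proved above.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cube}]
The set $T=n^{-1/2}\{-1,1\}^n$ is homogeneous. For every strategy $x$,
$$\int_0^1Q_x\,d\sigma=\sup\limits_v\Exp\int_0^1\bigl(2\langle x,v_r\rangle-\|v_r\|^2\bigr)d\sigma(r),$$
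where $v$ runs over bounded adapted processes. Put $v=u/\sqrt n$ and optimize over $x$ first.
The terms of \eqref{defG} which depend on $x$ then contribute
$$-\sup\limits_u\frac1n\sum\limits_{i=1}^n\Exp\Bigl(2\Bigl|\int_0^1\sigma\,dB^i+\sqrt\alpha\int_0^1u^i\,d\sigma\Bigr|
-\sqrt\alpha\int_0^1(u^i)^2d\sigma\Bigr).$$
Conditioning on the other coordinates of $B$ shows that the $i$-th summand can be maximized among processes $u^i$
adapted to $B^i$ alone. So $\G(T)$ equals the one-dimensional expression with parameter $N/n$.
The substitution $\sigma=\sqrt\alpha\,\tilde\sigma$ shows that this expression is continuous in the parameter.
Theorem~\ref{main}, Gaussian concentration and the Borel--Cantelli lemma complete the proof.
\end{proof}

\end{document}
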